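\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Od}{\mathcal{O}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\CUT}{CUT}

\title{Lower Bounds for Hyperbolic Programming from Partial Derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of writing a polytope as a projection of a slice of the hyperbolicity cone of a polynomial $p$. Linear, second-order cone and semidefinite extended formulations are all special cases. We prove that for the cut polytope on $N$ vertices, $p$ must have degree $2^{\Omega(N^{2/9})}$, however many variables it has and however hard it is to evaluate. Bounds of $2^{\Omega(N^{1/9})}$ follow for traveling salesman and stable set polytopes, and all of these bounds also hold for duals of hyperbolicity cones. To our knowledge, no superpolynomial lower bound on hyperbolic lifts was known for any family of polytopes.

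The lower bound of Lee, Raghavendra and Steurer for semidefinite programs works with squares of matrices, which a general hyperbolic polynomial does not provide. We work with the partial derivatives of $p$ instead.
\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a finite-dimensional real vector space. A homogeneous polynomial $p$ of degree $d\ge1$ on $V$ is \emph{hyperbolic} with respect to $e\in V$ if $p(e)>0$ and, for every $x\in V$,
\begin{equation}\label{hyp}
p(te-x)=p(e)\prod_{i=1}^d\bigl(t-\lambda_i(x)\bigr)
\end{equation}
for some real numbers $\lambda_i(x)$, called the \emph{eigenvalues} of $x$. The points with no negative eigenvalue form the \emph{hyperbolicity cone} $K$ of $p$. This cone is convex \cite{Gar}, and interior point methods optimize over its affine slices using the barrier $-\log p$, whose parameter is $d$ \cite{Gul,Ren}. A \emph{hyperbolic lift of degree $d$} of a set $P$ is a representation
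\[
P=\Pi(K\cap L),
\]
where $K$ is such a cone, $L$ is an affine subspace and $\Pi$ is an affine map.

For example, $p=x_1\cdots x_d$ gives the linear programs with $d$ inequalities, and the determinant of a symmetric $d\times d$ matrix gives the semidefinite programs of size $d$. The polynomial $x_0^2-x_1^2-\cdots-x_m^2$ gives the Lorentz cone, with degree two for every $m$. Degrees add under products of cones. So a second-order cone program with $r$ constraints of arbitrary dimension has degree at most $2r$.

Hyperbolic programs go beyond these examples. Some hyperbolicity cones need exponentially large matrices to be written as slices of the semidefinite cone \cite{RRSW}, and a recent preprint exhibits ones with no semidefinite lift at all \cite{OAIa}. It is therefore natural to ask whether they escape the known lower bounds for polytopes of NP-hard problems. The central case is the cut polytope
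\[
\CUT_N:=\conv\{\beta\beta^{\mathrm T}:\beta\in\{\pm1\}^N\}.
\]

\begin{question}\label{q}
Does $\CUT_N$ have a hyperbolic lift of degree polynomial in $N$?
\end{question}

The conjecture $\mathrm{NP}\not\subseteq\mathrm{P/poly}$ does not by itself suggest an answer, since a hyperbolic polynomial of small degree may be very hard to evaluate. We answer the question unconditionally.

\begin{theorem}\label{main}
Every hyperbolic lift of $\CUT_N$ has degree $2^{\Omega(N^{2/9})}$.
\end{theorem}

\subsection{Previous approaches to lower bounds for lifts}
Building on Yannakakis \cite{Yan}, Fiorini et al.\ \cite{FMPTW} proved that linear lifts of $\CUT_N$ have size $2^{\Omega(N)}$. Lee, Raghavendra and Steurer \cite{LRS} proved the bound $2^{\Omega(N^{2/13})}$ for semidefinite lifts. Theirs is the work closest to ours, and Theorem \ref{main} contains that bound. They replace one side of a semidefinite factorization by the square of a matrix polynomial of low degree, and then apply a sum-of-squares lower bound of Grigoriev \cite{Gri}. Exponential semidefinite lower bounds have recently been obtained for constraint satisfaction problems \cite{KL} and for the matching polytope \cite{OAIb}. None of these results applies to a cone without a small semidefinite lift.

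Counting arguments produce $0/1$ polytopes without small linear or semidefinite lifts \cite{Rot,BDP}. They rely on a small lift having a short description, while a polynomial of degree $N$ in $N$ variables already has exponentially many coefficients.

For hyperbolicity cones themselves, the obstructions we know of come from chains of faces, whose length is bounded in terms of the degree. Saunderson \cite{Sau} used this to show that sufficiently neighborly cones have no lift over a product of hyperbolicity cones of small degree. For the total degree of a lift of a polytope, the length of a chain gives a bound that is only linear in the dimension.

\subsection{Our approach}
Brand and Pratt \cite{BP} compute apolar inner products $g(\partial_1,\ldots,\partial_n)f$ without the power sum decomposition of $f$ that earlier algorithms needed. They run a computation step by step on the partial derivatives of $f$, at a cost that depends only on those derivatives. Our argument resembles theirs in this respect. Here the missing decomposition is a determinantal representation of $p$, and the computation is Newton's recurrence. Run on the derivatives of $p$ of order at most $q$, it yields $\sum_i g(\lambda_i(x))$ for any univariate $g$ of degree $q$. The outcome has degree at most $q$ in $x$, no matter how large $d$ is. When $g$ is a square, it detects a negative eigenvalue without cancellation.

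We apply this to a pair of sets that polynomials of low degree cannot tell apart. Let $n$ be a multiple of $4$. Let $\Ev$ and $\Od$ be the sets of vectors in $\{\pm1\}^n$ with an even and an odd number of minus signs, respectively. If $\alpha\in\Od$ and $\beta\in\Ev$, then $\alpha\cdot\beta\equiv2\pmod4$, so
\begin{equation}\label{valid}
(\alpha\cdot\beta)^2\ge4 .
\end{equation}
This is a linear inequality in $\beta\beta^{\mathrm T}$. Our main technical result says that a cone of small degree cannot enforce it for all $\alpha$.

\begin{theorem}\label{weights}
There is a constant $\kappa>0$ such that the following holds for all large multiples $n$ of $4$, with $k:=\lfloor\kappa n^{2/9}\rfloor$. Let $K$ be the hyperbolicity cone of a polynomial of degree at most $2^k$, and let $a:\Ev\to K$ be any map. Then there are $\alpha\in\Od$ and weights $w_\beta\in[-3,3]$ such that
\[
\sum_{\beta\in\Ev}w_\beta=1,\qquad
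\sum_{\beta\in\Ev}w_\beta\,a(\beta)\in K,\qquad
\sum_{\beta\in\Ev}w_\beta\,(\alpha\cdot\beta)^2\le2 .
\]
\end{theorem}

If $\alpha$ were allowed to lie in $\Ev$, we could simply average $a(\beta)$ over the $\beta$ orthogonal to $\alpha$. We show that this average is, for nearly all $\alpha\in\Ev$, very close to a polynomial $F(\alpha)$ of degree $k$. Approximate membership of $F(\alpha)$ in $K$ is then measured by a polynomial in $\alpha$ of degree less than $n$. Such a polynomial has the same mean on $\Ev$ and on $\Od$, so approximate membership carries over to some $\alpha\in\Od$.

Several ingredients have precedents. Testing a lift against a signed density of low degree comes from \cite{LRS}. Our choice of the direction $e$ is an analog of the rescaling in \cite{BDP}. Klartag and Regev \cite{KR} used hypercontractivity to analyze averages over a random equator of the sphere. The use of Chebyshev polynomials, and of the fact that parity has full degree, is standard in the polynomial method.

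\subsection{Applications}
Theorem \ref{weights} yields Theorem \ref{main}, and also shows that the polytope $\conv\{\beta\beta^{\mathrm T}:\beta\in\Ev\}$ needs degree $2^{\Omega(n^{2/9})}$ even to be approximated within a factor $1+1/n$ (Corollary \ref{approx}). Known reductions then give the bound $2^{\Omega(N^{1/9})}$ for the traveling salesman polytope on $N$ cities and for stable set polytopes of some $N$-vertex graphs (Corollary \ref{tsp}). The same bounds hold for lifts over the dual cone $K^*$, which need not be a hyperbolicity cone (Corollary \ref{dual}).

We do not claim that the exponent $2/9$ is optimal, and we do not improve the recent bounds for the semidefinite case. Our argument does not cover the matching polytope.

\subsection{Paper outline}
Section \ref{sec:der} obtains spectral information from derivatives and uses it to pass from $\Ev$ to $\Od$. Section \ref{sec:avg} constructs $F$ and proves Theorem \ref{weights}. Section \ref{sec:app} contains the applications, including the proof of Theorem \ref{main}.

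\section{Reading eigenvalues from partial derivatives}\label{sec:der}

Throughout, $p$ is a hyperbolic polynomial of degree $d$ with cone $K$. The only fact about hyperbolicity that we quote is G\aa rding's theorem \cite{Gar} (see also \cite{Ren}): $K$ is a closed convex cone with nonempty interior, and $p$ is hyperbolic with respect to every interior point of $K$, with the same cone $K$. In particular $p>0$ on the interior.

We write $x\preceq y$ if $y-x\in K$. The dual cone $K^*$ consists of the linear functionals that are nonnegative on $K$. Eigenvalues depend on the chosen interior point $e$. By \eqref{hyp}, $t_1e\preceq x\preceq t_2e$ holds exactly when all eigenvalues of $x$ lie in $[t_1,t_2]$. For a univariate polynomial $g$ we put $\tr g(x):=\sum_i g(\lambda_i(x))$, and we put
\[
\|x\|:=\Bigl(\sum_i\lambda_i(x)^2\Bigr)^{1/2},\qquad\text{so that}\qquad -\|x\|e\preceq x\preceq\|x\|e .
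\]
We write $\partial_x$ for the derivative in direction $x$, and $\sigma_j$ for the $j$th elementary symmetric polynomial. All expectations and probabilities are uniform.

\begin{prop}\label{newton}
If $g$ has degree at most $q$, then $x\mapsto\tr g(x)$ is a polynomial on $V$ of degree at most $q$. Moreover, $\|x\|^2$ is a positive semidefinite quadratic form.
\end{prop}
\begin{proof}
By \eqref{hyp} and homogeneity, $p(e+tx)=p(e)\prod_i(1+t\lambda_i(x))$. Comparing with Taylor's formula gives
\begin{equation}\label{taylor}
\sigma_j(\lambda(x))=\frac{(\partial_x^{\,j}p)(e)}{j!\,p(e)},
\end{equation}
which is a form of degree $j$ in $x$ (and is zero for $j>d$). The power sums $N_j=\sum_i\lambda_i(x)^j$ satisfy
\[
N_j=\sum_{i=1}^{j-1}(-1)^{i-1}\sigma_iN_{j-i}+(-1)^{j-1}j\sigma_j .
\]
By induction, $N_j$ is a form of degree $j$ in $x$. Both claims follow, since $\|x\|^2=N_2\ge0$.
\end{proof}

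The first derivatives also let us choose a point that dominates a given finite set.

\begin{lem}\label{center}
Let $A$ be a nonempty finite subset of the interior of $K$. There is $b\in\conv A$ such that $x\preceq d\,b$ for all $x\in A$.
\end{lem}
\begin{proof}
Let $b$ maximize $p$ on $\conv A$. For $x\in A$ we have $(\partial_{x-b}p)(b)\le0$, so $(\partial_xp)(b)\le d\,p(b)$ by Euler's identity. Apply \eqref{taylor} with $j=1$ and with $b$ in place of $e$. The eigenvalues of $x$ with respect to $b$ are nonnegative and have sum at most $d$. Hence each is at most $d$.
\end{proof}

We now show that approximate membership in $K$ passes from $\Ev$ to $\Od$. For a polynomial $W$ on $\R^n$ of degree at most $n$,
\begin{equation}\label{parity}
\partial_1\cdots\partial_nW=\E_{\alpha\in\{\pm1\}^n}\alpha_1\cdots\alpha_nW(\alpha)=\tfrac12\Bigl(\E_{\Ev}W-\E_{\Od}W\Bigr),
\end{equation}
as one checks on monomials. This is the apolar inner product with $x_1\cdots x_n$, evaluated through the usual power sum decomposition of that monomial. It vanishes when $\deg W<n$.

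\begin{prop}\label{transfer}
Let $k\ge3$ be an integer with $d\le2^k$. Let $R\ge1$ and $s:=\lceil k\sqrt{nR}\,\rceil$, and suppose that $2ks<n$. Let $F:\R^n\to V$ be a polynomial map of degree at most $k$ such that
\begin{enumerate}
\item $\|F(\alpha)\|\le2^{3k}$ for all $\alpha\in\Ev$, and
\item $-\frac1{2n}e\preceq F(\alpha)\preceq R\,e$ for all but at most a $2^{-9ks}$ fraction of $\alpha\in\Ev$.
\end{enumerate}
Then $F(\alpha)+\frac1ne\in K$ for some $\alpha\in\Od$.
\end{prop}
\begin{proof}
Let $T_s$ be the Chebyshev polynomial of degree $s$, and set
\[
g(t):=T_s\Bigl(1-\frac{t+1/(2n)}{R}\Bigr)^2 .
\]
We have $|T_s|\le1$ on $[-1,1]$. For $|y|\ge1$, the formula
\[
T_s(y)=\tfrac12\bigl(y+\sqrt{y^2-1}\bigr)^s+\tfrac12\bigl(y-\sqrt{y^2-1}\bigr)^s
\]
gives $|T_s(y)|\le(2|y|)^s$, and $T_s(1+\delta)\ge\frac12(1+\sqrt{2\delta})^s$ for $\delta\ge0$. Also $1+z\ge2^z$ for $z\in[0,1]$. Therefore
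\begin{align*}
g(t)&\le1 &&\text{if } -\tfrac1{2n}\le t\le R,\\
g(t)&\le2^{2s(3k+2)}\le2^{8ks} &&\text{if } |t|\le2^{3k},\\
g(t)&\ge\tfrac14\bigl(1+(nR)^{-1/2}\bigr)^{2s}\ge2^{2k-2} &&\text{if } t\le-\tfrac1n .
\end{align*}

Let $W(\alpha):=\tr g(F(\alpha))$. By Proposition \ref{newton}, $W$ is a polynomial of degree at most $2ks<n$. By \eqref{parity} and the first two bounds on $g$,
\[
\E_{\Od}W=\E_{\Ev}W\le d+2^{-9ks}\cdot d\,2^{8ks}\le2^k+1<2^{2k-2}.
\]
Choose $\alpha\in\Od$ with $W(\alpha)<2^{2k-2}$. Since $g\ge0$ on $\R$, the third bound shows that every eigenvalue of $F(\alpha)$ exceeds $-1/n$.
\end{proof}

\section{Averaging over slices of the cube}\label{sec:avg}

Put $\eta:=2^{-20}$, and fix $\kappa>0$ with $207\kappa^{9/4}\le\eta/5$. In this section $n$ is a sufficiently large multiple of $4$ and $k=\lfloor\kappa n^{2/9}\rfloor$. We freely use that $k/\log n\to\infty$ and $k^3/n\to0$. For $\alpha,\gamma\in\{\pm1\}^n$, we write $\alpha\gamma$ for the coordinatewise product, and $\alpha^S:=\prod_{i\in S}\alpha_i$.

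For a multiple $u$ of $4$ with $|u|\le n$, define
\[
B_u:=\Bigl\{\gamma\in\{\pm1\}^n:\sum_i\gamma_i=u\Bigr\},\qquad
\mu_u:=2^{-n}|B_u|,\qquad
c_j(u):=\E_{\gamma\in B_u}\gamma_1\cdots\gamma_j .
\]
The sets $B_u$ partition $\Ev$. Let $U$ be the set of multiples $u$ of $4$ with $|u|\le\sqrt{nk}$.

\begin{lem}\label{slices}
The function $c_j$ agrees with a polynomial in $u$ of degree at most $j$. For $u\in U$ and $1\le j\le n$,
\[
\mu_u\ge\frac{\exp(-u^2/n)}{\sqrt{2n}},\qquad
\sum_{S\subseteq[n]}c_{|S|}(u)^2=\frac1{\mu_u},\qquad
|c_j(u)|\le2^k\Bigl(\frac jn\Bigr)^{j/2}.
\]
\end{lem}
\begin{proof}
By symmetry, $\binom njc_j(u)=\sigma_j(\gamma)$ for any $\gamma\in B_u$. The odd power sums of $\gamma$ equal $u$ and the even ones equal $n$, so Newton's identities give the first claim.

We have $\mu_0\ge1/\sqrt{2n}$. With $i=|u|/2\le n/4$,
\[
\frac{\mu_0}{\mu_u}=\prod_{l=1}^{i}\Bigl(1+\frac{2l-1}{n/2-l+1}\Bigr)\le\exp\Bigl(\frac{4i^2}n\Bigr)=\exp\Bigl(\frac{u^2}n\Bigr).
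\]
In particular $\mu_u\ge2^{-2k}$. The identity is Parseval's formula for the function $\mathbf 1_{B_u}/\mu_u$. It implies $\binom njc_j(u)^2\le2^{2k}$, and the last bound follows from $\binom nj\ge(n/j)^j$.
\end{proof}

Given a map $a:\Ev\to K$, put $\hat a(S):=\E_{\beta\in\Ev}\beta^Sa(\beta)$ and $\bar a:=\hat a(\emptyset)$. Define
\[
G(\alpha,u):=\E_{\gamma\in B_u}a(\alpha\gamma)\quad(\alpha\in\Ev),\qquad
F(\alpha,u):=\sum_{|S|\le k}c_{|S|}(u)\,\alpha^S\,\hat a(S)\quad(\alpha\in\R^n).
\]
Thus $G(\alpha,u)\in K$, while $F$ is a polynomial of degree at most $k$ in $\alpha$ and at most $k$ in $u$. Having fixed $e$, we call $\alpha\in\Ev$ \emph{good} if
\[
\|G(\alpha,u)-F(\alpha,u)\|\le2^{-5k}\qquad\text{for all }u\in U.
\]

\begin{lem}\label{smooth}
Suppose that $\|a(\beta)\|\le2^{2k}$ for all $\beta\in\Ev$. Then $\|F(\alpha,0)\|\le2^{3k}$ for all $\alpha\in\Ev$, and all but at most a $2^{-\eta n/5}$ fraction of $\alpha\in\Ev$ are good.
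\end{lem}
\begin{proof}
The vectors $\hat a(S)$ are the Fourier coefficients of the function that equals $2a$ on $\Ev$ and $0$ on $\Od$. By Proposition \ref{newton}, $\|\cdot\|^2$ is a sum of squares of linear forms. So Parseval's formula gives $\sum_S\|\hat a(S)\|^2\le M^2$, where $M:=2^{2k+1}$. By Cauchy--Schwarz and Lemma \ref{slices},
\[
\|F(\alpha,0)\|\le\mu_0^{-1/2}M\le2^{3k}.
\]

Let $a_j(\alpha):=\sum_{|S|=j}\alpha^S\hat a(S)$. On $\Ev$ we have $\alpha^S=\alpha^{[n]\setminus S}$, and hence $a_j=a_{n-j}$. It follows that $a=\sum_{j<n/2}a_j+\frac12a_{n/2}$ on $\Ev$. The mean of $a_j(\alpha\gamma)$ over $\gamma\in B_u$ is $c_j(u)a_j(\alpha)$. Therefore, for $\alpha\in\Ev$ and $u\in U$,
\begin{equation}\label{tail}
\|G(\alpha,u)-F(\alpha,u)\|\le2^k\sum_{k<j\le n/2}(j/n)^{j/2}\,\|a_j(\alpha)\| .
\end{equation}

Now let $\alpha$ be uniform in $\{\pm1\}^n$. Bonami's inequality \cite[Theorem 9.21]{OD} states that
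\[
(\E|f|^r)^{1/r}\le(r-1)^{j/2}(\E f^2)^{1/2}
\]
for every real $r\ge2$ and every real polynomial $f$ of degree at most $j$ on the cube. Apply it to each linear form in $\|\cdot\|^2$, and use the triangle inequality in $L^{r/2}$. This gives $(\E\|a_j\|^r)^{1/r}\le r^{j/2}M$. There are two ranges of $j$.
\begin{enumerate}
\item If $k<j\le\eta n/2$, take $r=\eta n/j$. By Markov's inequality, $\|a_j(\alpha)\|\le(4r)^{j/2}M$ except with probability at most $2^{-jr}=2^{-\eta n}$. When this bound holds, the $j$th summand in \eqref{tail} is at most $(4\eta)^{j/2}M=2^{-9j}M$.
\item If $\eta n/2<j\le n/2$, use $\E\|a_j\|^2\le M^2$. Then $\|a_j(\alpha)\|\le2^{j/4}M$ except with probability at most $2^{-j/2}\le2^{-\eta n/4}$. When this bound holds, the $j$th summand is at most $2^{-j/4}M\le2^{-\eta n/8}M$.
\end{enumerate}
Since $\Ev$ is half of the cube, all these bounds hold outside a fraction $2n\,2^{-\eta n/4}\le2^{-\eta n/5}$ of $\Ev$. When they do, the right side of \eqref{tail} is at most
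\[
2^kM\Bigl(\sum_{j>k}2^{-9j}+n2^{-\eta n/8}\Bigr)\le2^{3k+1}\cdot2^{-9k}\le2^{-5k}.\qedhere
\]
\end{proof}

For good $\alpha$, the eigenvalues of $F(\alpha,0)$ are at least $-2^{-5k}$. We also need to bound them from above. The relation $2\mu_0G(\alpha,0)\preceq\bar a$ would give a bound of order $\sqrt n$. We improve this to $\sqrt k$ by using the low degree of $F$ in $u$, through the following discrete inequality of Nikolskii type.

\begin{lem}\label{nik}
Let $\phi$ be a real polynomial of degree at most $r$, and let $m\ge4(r+1)^2$ be an integer. Then
\[
|\phi(0)|\le\frac{12(r+1)}m\sum_{i=-m}^m|\phi(i)| .
\]
\end{lem}
\begin{proof}
Assume $\phi\ne0$. The function $\psi(\theta):=\phi(m\cos\theta)\sin\theta$ is an odd trigonometric polynomial of degree at most $r+1$, and $H:=\max|\psi|\ge|\phi(0)|$. After replacing $\phi(t)$ by $\phi(-t)$ if needed, the maximum is attained at some $\theta_0\in[0,\pi/2]$.

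Bernstein's inequality states that $|\psi'|\le(r+1)H$. As $\psi(0)=0$, we get $\theta_0\ge1/(r+1)$. We also get $|\psi|\ge H/2$ on the closed interval $J$ of length $1/(r+1)$ centered at $\theta_0$. Since $J\subseteq[\theta_0/2,3\theta_0/2]$, concavity of the sine and the bound $\sin(3\pi/4)>1/2$ give
\[
\tfrac12\sin\theta_0\le\sin\theta\le\tfrac32\sin\theta_0\qquad(\theta\in J).
\]
So the interval $\{m\cos\theta:\theta\in J\}$ has length at least $\frac{m\sin\theta_0}{2(r+1)}\ge\frac m{\pi(r+1)^2}\ge1$. It therefore contains at least $\frac{m\sin\theta_0}{4(r+1)}$ integers. At each of them $|\phi|\ge H/(3\sin\theta_0)$, and summing proves the claim.
\end{proof}

\begin{lem}\label{upper}
Suppose that $\bar a\preceq2e$. Then every good $\alpha$ satisfies
\[
-2^{-5k}e\preceq F(\alpha,0)\preceq500\sqrt k\,e .
\]
\end{lem}
\begin{proof}
The lower bound holds because $G(\alpha,0)\in K$. For the upper bound, it suffices to show that $\ell(F(\alpha,0))\le500\sqrt k\,\ell(e)$ for each $\ell\in K^*$. Let $m:=\lfloor\sqrt{nk}/4\rfloor$, and define
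\[
\phi(t):=\ell\bigl(F(\alpha,4t)\bigr)\Bigl(1-\frac{(4t)^2}{nk}\Bigr)^k ,
\]
a polynomial of degree at most $3k$. For $u=4t\in U$, the second factor is nonnegative and at most $\exp(-u^2/n)\le\sqrt{2n}\,\mu_u$. The first factor has absolute value at most $\ell(G(\alpha,u))+2^{-5k}\ell(e)$.

Since the sets $B_u$ partition $\Ev$, we have $\sum_{u\in U}\mu_uG(\alpha,u)\preceq\bar a/2\preceq e$. Hence
\[
\sum_{i=-m}^m|\phi(i)|\le\sqrt{2n}\,(1+2^{-5k})\,\ell(e)\le2\sqrt n\,\ell(e).
\]
For large $n$ we have $m\ge\sqrt{nk}/5\ge4(3k+1)^2$. Lemma \ref{nik} now gives
\[
\ell(F(\alpha,0))=\phi(0)\le\frac{48k}{\sqrt{nk}/5}\cdot2\sqrt n\,\ell(e)=480\sqrt k\,\ell(e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}]
First suppose that every $a(\beta)$ lies in the interior of $K$. Let $b$ be the point that Lemma \ref{center} provides for the image of $a$. We take eigenvalues with respect to the interior point
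\[
e:=\Bigl(1-\frac1n\Bigr)\bar a+\frac1n\,b .
\]
Then $\bar a\preceq2e$ and $0\preceq a(\beta)\preceq nd\,e$. In particular $\|a(\beta)\|\le nd^{3/2}\le2^{2k}$, so Lemmas \ref{smooth} and \ref{upper} apply.

Put $R:=500\sqrt k$ and $s:=\lceil k\sqrt{nR}\,\rceil\le23k^{5/4}\sqrt n$. By the choice of $\kappa$,
\[
9ks\le207k^{9/4}\sqrt n\le\eta n/5 .
\]
Also $2^{-5k}\le1/(2n)$. So $F(\cdot,0)$ satisfies all hypotheses of Proposition \ref{transfer}, and there is $\alpha\in\Od$ with
\begin{equation}\label{inK}
F(\alpha,0)+\tfrac1ne\in K .
\end{equation}

We now express this point in terms of the $a(\beta)$. Let $D(\gamma):=\sum_{|S|\le k}c_{|S|}(0)\gamma^S$, so that
\[
F(\alpha,0)=\E_{\beta\in\Ev}D(\alpha\beta)\,a(\beta).
\]
The function $D$ is the part of $\mathbf 1_{B_0}/\mu_0$ of degree at most $k$. Let $f$ be a polynomial of degree at most $2$. Since $k+2<n$, equation \eqref{parity} gives
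\[
\E_{\beta\in\Ev}D(\alpha\beta)f(\alpha\beta)=\E_{\gamma\in\{\pm1\}^n}D(\gamma)f(\gamma)=\E_{\gamma\in B_0}f(\gamma).
\]
Taking $f=1$ and $f=(\sum_i\gamma_i)^2$, we obtain
\begin{equation}\label{moments}
\E_{\beta\in\Ev}D(\alpha\beta)=1,\qquad \E_{\beta\in\Ev}D(\alpha\beta)(\alpha\cdot\beta)^2=0 .
\end{equation}
Next, write $e=\sum_\beta\nu_\beta a(\beta)$, where $\nu$ is a mixture of the uniform distribution, with weight $1-1/n$, and a distribution representing $b$, with weight $1/n$. The function $(\alpha\cdot\beta)^2$ has mean $n$ on $\Ev$ and is at most $n^2$. So $\sum_\beta\nu_\beta(\alpha\cdot\beta)^2\le2n$. Define
\[
w_\beta:=\frac n{n+1}\Bigl(\frac{D(\alpha\beta)}{2^{n-1}}+\frac{\nu_\beta}n\Bigr).
\]
As $|D|\le2^n$, we have $|w_\beta|\le3$. The three required properties follow from \eqref{inK}, \eqref{moments} and the bound for $\nu$.

For a general map $a$, fix an interior point $e_0$ of $K$ and apply the above to $a+e_0/i$ for $i=1,2,\ldots$. Along a subsequence, $\alpha$ is constant and the weights converge. Since $K$ is closed, the limiting weights work for $a$.
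\end{proof}

\section{Applications}\label{sec:app}

We keep $n$ and $k$ as in Theorem \ref{weights}. Let
\[
P_n:=\conv\{\beta\beta^{\mathrm T}:\beta\in\Ev\}.
\]
The identity matrix $I$ is the mean of $\beta\beta^{\mathrm T}$ over $\Ev$, and we dilate $P_n$ about it.

\begin{cor}\label{approx}
If $P_n\subseteq Q\subseteq I+(1+\frac1n)(P_n-I)$, then every hyperbolic lift of $Q$ has degree greater than $2^k$.
\end{cor}
\begin{proof}
By \eqref{valid}, every $X\in Q$ and $\alpha\in\Od$ satisfy
\[
\alpha^{\mathrm T}X\alpha\ge n+\Bigl(1+\frac1n\Bigr)(4-n)>3 .
\]
Suppose that $Q=\Pi(K\cap L)$ is a lift of degree at most $2^k$. For $\beta\in\Ev$, choose $a(\beta)\in K\cap L$ with $\Pi(a(\beta))=\beta\beta^{\mathrm T}$. Take $\alpha$ and $w$ from Theorem \ref{weights}. The point $\sum_\beta w_\beta a(\beta)$ lies in $K$, and it lies in $L$ because the weights sum to one. Its image $X=\sum_\beta w_\beta\beta\beta^{\mathrm T}$ belongs to $Q$ and satisfies $\alpha^{\mathrm T}X\alpha\le2$, a contradiction.
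\end{proof}

A lift of a polytope gives a lift of each of its faces over the same cone, by adding one equation to $L$. It also gives a lift of each affine image, by composing with $\Pi$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $n$ be the largest multiple of $4$ with $3n/2\le N$. Let $z\in\R^N$ have $n$ entries equal to $1$, followed by $n/2$ entries equal to $-2$, followed by zeros. The inequality $z^{\mathrm T}Xz\ge0$ is valid for $\CUT_N$. It defines a face whose vertices come from the sign vectors $(\beta,\gamma,\ldots)$ with
\[
\sum_{i=1}^n\beta_i=2\sum_{j=1}^{n/2}\gamma_j .
\]
As $n/2$ is even, the right side ranges over exactly the multiples of $4$ in $[-n,n]$. So $\beta$ extends to such a vector if and only if $\beta\in\Ev$. Taking the top left $n\times n$ block therefore maps this face onto $P_n$. Now apply Corollary \ref{approx} with $Q=P_n$.
\end{proof}

\begin{cor}\label{tsp}
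Every hyperbolic lift of the traveling salesman polytope on $N$ cities has degree $2^{\Omega(N^{1/9})}$. The same holds for the stable set polytopes of some family of $N$-vertex graphs.
\end{cor}
\begin{proof}
The correlation polytope $\conv\{xx^{\mathrm T}:x\in\{0,1\}^m\}$ is affinely isomorphic to $\CUT_{m+1}$. It is shown in \cite{FMPTW} to be a linear image of a face of the traveling salesman polytope on $O(m^2)$ cities, and of a face of the stable set polytope of a graph with $O(m^2)$ vertices. Adding cities or isolated vertices preserves these properties. Apply Theorem \ref{main} with $m=\Theta(\sqrt N)$.
\end{proof}

Finally, the symmetry between $\Ev$ and $\Od$ lets us treat dual cones.

\begin{cor}\label{dual}
The bounds of Theorem \ref{main} and Corollary \ref{tsp} also hold for representations $\Pi(K^*\cap L)$, where $K$ is a hyperbolicity cone and the degree is that of its polynomial.
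\end{cor}
\begin{proof}
By the reductions above, it suffices to rule out $P_n=\Pi(K^*\cap L)$ when $p$ has degree less than $2^k$. Given such a representation, choose $y_\beta\in K^*\cap L$ with $\Pi(y_\beta)=\beta\beta^{\mathrm T}$ for each $\beta\in\Ev$.

Fix $\alpha\in\Od$. The affine function $y\mapsto\alpha^{\mathrm T}\Pi(y)\alpha-4$ is nonnegative on $K^*\cap L$. Let $C_1:=K^*\times\R_{\ge0}$, and let $C_2$ be the linear span of $L\times\{1\}$. Points with positive last coordinate are dense in $C_1\cap C_2$, so the homogenization of this function is nonnegative on $C_1\cap C_2$. For closed convex cones, $(C_1\cap C_2)^*$ is the closure of $C_1^*+C_2^*$. Here $C_1^*=K\times\R_{\ge0}$, and the elements of $C_2^*$ vanish on $L\times\{1\}$. Hence there is $(x_\alpha,t_\alpha)\in K\times\R_{\ge0}$ with
\[
\bigl|\,y_\beta(x_\alpha)+t_\alpha-(\alpha\cdot\beta)^2+4\,\bigr|\le2^{-n}\qquad\text{for all }\beta\in\Ev .
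\]

The cone $K\times\R_{\ge0}$ is the hyperbolicity cone of $p(x)t$, which has degree at most $2^k$. Negating the first coordinate exchanges $\Ev$ and $\Od$ and preserves inner products, so Theorem \ref{weights} also holds with the two sets exchanged. Apply it to the map $\alpha\mapsto(x_\alpha,t_\alpha)$. We obtain $\beta\in\Ev$ and weights $w_\alpha\in[-3,3]$ with
\[
0\le\sum_{\alpha\in\Od}w_\alpha\bigl(y_\beta(x_\alpha)+t_\alpha\bigr)\le2-4+3\cdot2^{n-1}\cdot2^{-n}<0,
\]
a contradiction.
\end{proof}

\end{document}
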